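\documentclass{amsart}
\usepackage{amssymb}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\dd{\mathfrak d}\def\lf{\mathfrak l}
\def\x{\mathfrak x}\def\cc{\mathfrak c}\def\n{\mathfrak n}\def\s{\mathfrak s}
\def\p{\mathfrak p}\def\q{\mathfrak q}\def\m{\mathfrak m}\def\rr{\mathfrak r}
\def\z{\mathfrak z}\def\tf{\mathfrak t}\def\uu{\mathfrak u}\def\vv{\mathfrak v}
\def\ii{\mathfrak i}\def\bb{\mathfrak b}\def\af{\mathfrak a}\def\kk{\mathfrak k}
\def\A{\mathcal A}\def\B{\mathcal B}\def\OO{\mathcal O}\def\ot{\otimes}
\def\ad{\operatorname{ad}}\def\ev{\operatorname{ev}}\def\Coind{\operatorname{Coind}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\title{Quantization of arbitrary Poisson homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

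\begin{abstract}
We prove that every Poisson homogeneous space of a finite-dimensional connected
Poisson group admits an equivariant local quantization. This extends the theorem of
Etingof and Kazhdan \cite{EK2} from the group to all of its homogeneous spaces, and
answers in finite dimensions the question with which their paper ends. As a
consequence, every coisotropic formal subgroup can be quantized. The proof is a
reduction to nilpotent orbits of semisimple Lie algebras.
\end{abstract}
\maketitle

\section{Local quantization of Poisson homogeneous spaces}

Our conventions are those of \cite{EK1,EK2}, with formal parameter $\hbar$. The ground
field $k$ is any field of characteristic zero. We fix an even Lie associator $\Phi$ with
rational coefficients \cite{Dr2}.

\subsection{Poisson homogeneous spaces}
A Lie algebra is \emph{quadratic} if it is finite-dimensional and carries an invariant
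nondegenerate symmetric form. A subalgebra $\cc$ is \emph{coisotropic} if
$\cc^\perp\subset\cc$, and \emph{Lagrangian} if $\cc^\perp=\cc$.

Let $G$ be a finite-dimensional Poisson group. It may be a formal group, a connected
affine algebraic group, or a connected real or complex Lie group. Let $\dd=\g\oplus\x$,
with $\x=\g^*$, be the double of its Lie bialgebra, and let
$r=\sum y_\alpha\ot x^\alpha\in\g\ot\x$ be the canonical element.

Let $X=G/H$ be a Poisson homogeneous space. Drinfeld's theorem \cite{Dr3} attaches to $X$
an $H$-stable Lagrangian subalgebra $\lf\subset\dd$ with $\g\cap\lf=\h$, from which the
bracket is recovered as follows. Let $D\supset G$ and $L\supset H$ be the formal
thickenings with Lie algebras $\dd$ and $\lf$. Then $X$ is a Poisson submanifold of its
formal thickening $Y=D/L$, where $\{f,f'\}=-\sum(y_\alpha f)(x^\alpha f')$.

\subsection{Local quantization}
Let $\OO_{\hbar,G}$ be the local quantization of $G$ constructed from $\Phi$ in
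\cite[Theorem 1.3]{EK2}. Let $\Delta_0$ denote the pullback under the action
$G\times X\to X$, and $D_X$ the sheaf of differential operators.

\begin{defn}
A local quantization of $X$ is a sheaf of $k[[\hbar]]$-algebras with a multiplicative
coaction $\Delta$ of $\OO_{\hbar,G}$, covered by trivializations $\OO_X[[\hbar]]$ whose
transition maps lie in $1+\hbar^2D_X[[\hbar]]$. In these trivializations we require
$$f*f'=ff'+\tfrac\hbar2\{f,f'\}+O(\hbar^2),\qquad \Delta f=\Delta_0f+O(\hbar^2).$$
The coefficients of $*$ must be bidifferential operators, and those of $\Delta f$ must be
differential operators applied to $\Delta_0f$.
\end{defn}

When one trivialization covers $X$, this is Definition 2.1 of \cite{EK2}.

\subsection{Existence of local quantization}
Our main result is the following.

\begin{thm}\label{main}
Every Poisson homogeneous space $X=G/H$ admits a local quantization. One trivialization
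suffices whenever $H^1(X,D_X)=0$, in particular if $X$ is formal, affine, or a real smooth
manifold.
\end{thm}

There is no condition on the Poisson structure or on $H$, which may be disconnected and
nonreductive.

\begin{thm}\label{coideal}
Let $\h$ be a subalgebra of a finite-dimensional Lie bialgebra $\g$ such that
$\delta(\h)\subset\h\wedge\g$. Then $U(\g)\h$ is the reduction of a left ideal of
$U_\hbar(\g)$ which is a two-sided coideal and has topologically free quotient. Dually,
the functions on the formal space $G/H$ deform to a coideal subalgebra of $\OO_{\hbar,G}$.
\end{thm}

\noindent{\bf Remarks.} 1. The case $X=G$ of Theorem \ref{main} is the main theorem of
\cite{EK2}. That paper also treats the case where $\h$ is a Lie subbialgebra, and the case
where $\g$ is a double and $\h$ is Lagrangian. Pulmann and \v Severa \cite{PS} extended the
group case to all Poisson Hopf algebras. Enriquez and Kosmann-Schwarzbach \cite{EKS}
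reformulated the problem for homogeneous spaces in quasi-Hopf terms. Many families of such
spaces have been quantized, often by dynamical twists \cite{DGS,EE,EEM,KST,LS,M}. The
existence problem solved by Theorem \ref{coideal} is left aside in \cite{CG}, and examples
are given in \cite{O}.

2. The space $Y$ is quantized in \cite{EK2}, so the task is to quantize the ideal of $X$
in $Y$. For a general Poisson submanifold, even a point, this can fail \cite{W}. We use an
induction modelled on Duflo's reduction of coadjoint orbits \cite{Du} and on the parabolic
reduction of double cosets \cite{LY}. It ends at nilpotent orbits, where we quote
\cite{L1,L2,LMM}.

\medskip
In Chapter 2 we state an existence theorem in the Drinfeld category and set up the
reductions. In Chapter 3 we deduce Theorems \ref{main} and \ref{coideal} from it. Chapters
4 and 5 contain its proof.

\section{Junctions}

All groups are formal from now on, except in Section 3.2 and except for groups of
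automorphisms.

\subsection{The Drinfeld category}
Let $\dd$ be quadratic, with Casimir tensor $\Omega$. We consider modules $V[[\hbar]]$,
with $V$ discrete or linearly compact, carrying a continuous $k[[\hbar]]$-linear action of
$\dd$. Associativity is given by $\Phi$, and the braiding is $\beta=s\,e^{\hbar\Omega/2}$,
where $s$ is the flip. Tensor products are completed. A product of a compact and a discrete
module is algebraic modulo each $\hbar^n$. Submodules and ideals are closed, and are called
\emph{flat} if the quotient has no $\hbar$-torsion. The antipode of $U(\dd)$ is denoted
by $S$.

We have $\Phi\equiv1\bmod\hbar^2$ and $\Phi_{321}=\Phi^{-1}$. Evenness gives
$S^{\ot3}(\Phi)=\Phi^{-1}$. Thus reversing the order of tensor factors, and passing to
duals, both respect associativity.

Let $\cc$ be coisotropic. Then $\n=\cc^\perp$ is an ideal of $\cc$, and $\dd'=\cc/\n$ is
quadratic. The inclusion $\Omega\in\cc\ot\cc+\n\ot\dd+\dd\ot\n$ gives the following
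principle, which we take from \cite{LS,S}.

\smallskip
(R) \emph{A tensor product of $\cc$-equivariant maps, all from $\dd$-modules to
$\dd'$-modules or all in the opposite direction, commutes with associativity and braiding.}

\smallskip
Let $M_\cc=(U(\dd)/U(\dd)\cc)[[\hbar]]$, with generator $1_\cc$, and let
$A_\cc=M_\cc^*=\OO(D/C)[[\hbar]]$. With their undeformed operations, $M_\cc$ is a
cocommutative coalgebra and $A_\cc$ is a commutative algebra in the Drinfeld category
\cite{EK1,LS}. For a $\dd'$-module $W$ put
$\Coind W=\operatorname{Hom}_\cc(U(\dd),W)$, and let $\ev:\Coind W\to W$ be evaluation
at $1$.

\subsection{Junctions}
A \emph{triple} $(\dd,\g,\lf)$ is a quadratic Lie algebra with two Lagrangian subalgebras.
Put $\h=\g\cap\lf$ and $P=A_\g\ot A_\lf$. Let $I_0\subset P$ consist of the functions
vanishing on the diagonal orbit $D/H\subset D/G\times D/L$.

\begin{defn}
A junction for $(\dd,\g,\lf)$ is a flat $\dd$-stable $(A_\g,A_\lf)$-subbimodule
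$I\subset P$ such that $I\equiv I_0\bmod\hbar^2$. Junctions modulo $\hbar^n$ are defined
in the same way.
\end{defn}

The submodule $I_0$ is a junction modulo $\hbar^2$, and it is a junction if $\g=\lf$. The
flip turns junctions for $(\dd,\g,\lf)$ into junctions for $(\dd,\lf,\g)$. Junctions for
two triples give a junction for their direct sum.

Give $P$ the braided tensor product algebra structure. By commutativity, right
multiplication by $A_\g$ is left multiplication composed with $\beta_{P,A_\g}$, and
similarly for $A_\lf$. Therefore $\dd$-stable subbimodules are two-sided ideals, and
$P^\dd$ is central.

Let $\Gamma$ be the group generated by $\operatorname{Gal}(\bar k/k)$ and the automorphisms
of the triple over $\bar k$. Objects over $\bar k$ that are stable under $\Gamma$ are
called \emph{characteristic}. They are defined over $k$.

\begin{thm}\label{junction}
Every triple has a characteristic junction.
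\end{thm}

\subsection{Induction, restriction and composition}
All constructions in the rest of this chapter commute with isomorphisms, including
semilinear ones.

\begin{lem}\label{sum}
Let $J_1,J_2$ be flat two-sided ideals in a deformation of a power series ring (in the
ordinary sense or in the Drinfeld category). If their reductions define transversal smooth
subvarieties, then $J_1+J_2$ is flat.
\end{lem}
\begin{proof}
Suppose $a_1+a_2=\hbar b$ with $a_i\in J_i$. Modulo $\hbar$, the intersection of the two
ideals is their product. Hence $a_1\equiv c\bmod\hbar$ for some
$c\in J_1J_2\subset J_1\cap J_2$. By flatness, $a_1-c\in\hbar J_1$ and
$a_2+c\in\hbar J_2$. Thus $b\in J_1+J_2$.
\end{proof}

Let $\cc,\n,\dd'$ be as above. For a Lagrangian subalgebra $\g$ put
$\g_\cc=(\g\cap\cc)+\n$ and $\g'=\g_\cc/\n$. These are Lagrangian subalgebras of $\dd$
and $\dd'$.

\begin{lem}\label{ops}
{\rm(i)} A junction for $(\dd',\g',\lf')$ determines one for $(\dd,\g_\cc,\lf_\cc)$.

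{\rm(ii)} If $\h+\cc=\dd$, a junction for $(\dd,\g,\lf)$ determines one for
$(\dd',\g',\lf')$.

{\rm(iii)} If $\n\subset(\g\cap\cc)+(\lf\cap\cc)$, then junctions for $(\dd,\g,\g_\cc)$,
$(\dd',\g',\lf')$ and $(\dd,\lf_\cc,\lf)$ determine one for $(\dd,\g,\lf)$.
\end{lem}
\begin{proof}
In each case we give a bimodule map onto a torsion-free module which, modulo $\hbar^2$, is
restriction to the diagonal orbit. Its kernel is the junction.

(i) We have $A_{\g_\cc}=\Coind A_{\g'}$, and $\Coind$ is exact. Take
$$A_{\g_\cc}\ot A_{\lf_\cc}\to\Coind(P')\to\Coind(P'/I').$$
This is a bimodule map by (R).

(ii) The group $C$ is transitive on $D/G$, $D/L$ and $D/H$. So $A_\g^\n=A_{\g'}$ and
$A_\lf^\n=A_{\lf'}$. Since $\n\cap(\g+\lf)=(\cc+\h)^\perp=0$, the image of $\h\cap\cc$ in
$\dd'$ is $\h'=\g'\cap\lf'$. Thus $\OO(D/H)^\n=\OO(D'/H')$. Take
$A_{\g'}\ot A_{\lf'}\to(P/I)^\n$. It is a bimodule map by (R). It is onto because its
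reduction maps onto $\OO(D/H)^\n$.

(iii) Using (i), we get three ideals in the algebra
$A_\g\ot A_{\g_\cc}\ot A_{\lf_\cc}\ot A_\lf$, one for each pair of adjacent factors. A
diagonal orbit submerses onto each of its two factors, so the three subvarieties are
transversal. By Lemma \ref{sum}, the quotient $B$ by the sum of the ideals is a flat
deformation of $\OO(Z)$, where $Z$ is the fiber product of the three orbits.

Modulo the action of $\dd$, a tangent vector to $Z$ is a pair in
$\g_\cc/(\g\cap\cc)\oplus\lf_\cc/(\lf\cap\cc)$. Represent it by $\nu_1,\nu_2\in\n$. By
hypothesis $\nu_1+a=\nu_2+b$ for some $a\in\g\cap\cc$ and $b\in\lf\cap\cc$. This element
of $\g_\cc\cap\lf_\cc$ produces the given tangent vector. So $\dd$ is transitive on $Z$,
with stabilizer $\h\cap\cc$. Since $\n\subset\g+\lf$, we have $\h\subset\cc$. Thus $Z=D/H$,
and we take the map $A_\g\ot A_\lf\to B$.
\end{proof}

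\subsection{Transversal reduction}
To apply Lemma \ref{ops}(iii) we need junctions for $(\dd,\lf_\cc,\lf)$.

\begin{prop}\label{trans}
If $\lf+\cc$ is a subalgebra, then $(\dd,\lf_\cc,\lf)$ has a canonical junction.
\end{prop}

The proof uses a lemma on duality. It is obtained by Drinfeld's cohomological method
\cite{Dr1} and is close to the cabling formula of \cite{LM}.

\begin{lem}\label{dual}
For discrete $V$ there is a natural invariant pairing $e_V:V^*\ot V\to k[[\hbar]]$, equal
to the usual one modulo $\hbar^2$, such that $e_{V\ot W}=e_W\circ(1\ot e_V\ot1)$ on
$(W^*\ot V^*)\ot(V\ot W)$. Associativity morphisms are understood on the right.
\end{lem}
\begin{proof}
Start with the usual pairing. Moving all operators to $V\ot W$, we can write the right side
as $e_{V\ot W}\circ(1\ot f)$. Here $f\in U(\dd)^{\ot2}[[\hbar]]$ is invariant and
$f\equiv1\bmod\hbar^2$. The associativity and braiding morphisms of the duals are adjoint
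to those of the modules under both pairings: under the right side by coherence, and under
the left side by Section 2.1. With $\Delta$ the usual coproduct, this gives
$$\Phi(f\ot1)(\Delta\ot1)(f)=(1\ot f)(1\ot\Delta)(f)\Phi,\qquad
f_{21}e^{\hbar\Omega/2}=e^{\hbar\Omega/2}f.$$
Invariant elements commute with $\Omega$, so $f_{21}=f$.

The lowest term $\hbar^nf_n$ of $f-1$ is therefore a symmetric invariant 2-cocycle of the
coalgebra $U(\dd)\cong S(\dd)$. The cobar complex of $S(\dd)$ retracts naturally onto
$\Lambda\dd$. So $f_n$ is the coboundary of a canonical central element $u_n$. Composing
$e_V$ with $1\pm\hbar^nu_n$ removes $f_n$ and preserves both identities. Now iterate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trans}]
The coisotropic subalgebra $\lf+\cc$ contains $\lf$ and $\lf_\cc$. By Lemma \ref{ops}(i) we
may replace $\dd$ by $(\lf+\cc)/(\lf+\cc)^\perp$, and so assume $\lf+\cc=\dd$. Then the
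$\n$-coinvariants of $M_\lf$ are $M_{\lf'}$. Let $\pi:M_\lf\to M_{\lf'}$ be the projection,
and recall that $A_{\lf_\cc}=\Coind A_{\lf'}$. Define $\dd$-maps
$$\kappa:A_{\lf_\cc}\ot M_\lf\to A_\cc,\qquad\psi:A_{\lf_\cc}\to A_\cc\ot A_\lf$$
by $\ev\circ\kappa=e_{M_{\lf'}}\circ(\ev\ot\pi)$ and
$(1\ot e_{M_\lf})(\psi\ot1)=\kappa$. The second equation has a unique solution, since this
is true modulo $\hbar$ for any right side.

The map $\psi$ is unital. By Lemma \ref{dual} and naturality of the braiding, it is
multiplicative if and only if
$$\kappa\circ(m\ot1)=m\circ(\kappa\ot1)(1\ot\beta^{-1})(1\ot\kappa\ot1)(1\ot1\ot\Delta)$$
on $A_{\lf_\cc}\ot A_{\lf_\cc}\ot M_\lf$, where $m$ denotes products. It suffices to check
this after composing with $\ev:A_\cc\to k[[\hbar]]$. By (R), $\beta^{-1}$ then becomes the
braiding with the unit object. What remains is the identity of Lemma \ref{dual} for
$V=W=M_{\lf'}$, composed with $\ev\ot\ev\ot\Delta\pi$. So $\psi$ is a homomorphism.

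Hence $a\ot b\mapsto\psi(a)(1\ot b)$ is a bimodule map
$A_{\lf_\cc}\ot A_\lf\to A_\cc\ot A_\lf$. It involves no braiding. Modulo $\hbar^2$ it is
therefore the restriction to the diagonal orbit $D/(L\cap C)=D/C\times D/L$. Its kernel is
a junction.
\end{proof}

\begin{cor}\label{ideal}
Assume Theorem \ref{junction} in dimensions less than $\dim\dd$. Let $\ii$ be a
characteristic ideal of $\dd$ such that $\n=(\g\cap\ii)+(\lf\cap\ii)$ is isotropic and
nonzero. Then the theorem holds for $(\dd,\g,\lf)$.
\end{cor}
\begin{proof}
The space $\cc=\n^\perp=(\g+\ii^\perp)\cap(\lf+\ii^\perp)$ is a coisotropic subalgebra. The
sums $\g+\cc=\g+\ii^\perp$ and $\lf+\cc=\lf+\ii^\perp$ are subalgebras. Apply Proposition
\ref{trans} twice, and then Lemma \ref{ops}(iii).
\end{proof}

\section{Junctions and quantized function algebras}

\subsection{The fiber functor}
Suppose $\g$ has a complementary Lagrangian subalgebra $\x$. We recall the following facts
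from \cite[Chapters 2--4]{EK1}.

The functor $F(V)=\operatorname{Hom}(M_\g\ot M_\x,V)\cong V$ has a tensor structure
$J=1+\hbar r/2+O(\hbar^2)$, given by the coproduct of $M_\g\ot M_\x$. It identifies the
Drinfeld category with modules over a quasitriangular Hopf algebra $U=U(\dd)[[\hbar]]$.
There are Hopf subalgebras $U_+=U_\hbar(\g)$ and $U_-$, deforming $U(\g)$ and $U(\x)$, such
that $U=U_-U_+$ and
$$R=\textstyle\sum R'\ot R''=1+\hbar r+O(\hbar^2)\in U_+\ot U_-.$$
The algebra $U_+$ consists of the operators $v\mapsto v\circ(1\ot\varphi)(\Delta\ot1)$ with
$\varphi\in F(M_\x)$, and $U_-$ is defined symmetrically.

The vector $1_\g\in F(M_\g)$ is the coalgebra map $1\ot\epsilon$. So it is group-like and
$U_+$-invariant. Likewise $1_\x$ is group-like and $U_-$-invariant. If $z\in\g$ normalizes
$\x$, then $z\in U_+$: take for $\varphi$ the tensor product of $\epsilon$ and the
endomorphism $1_\x\mapsto z1_\x$.

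The algebra $\A=F(M_\lf)^*$ quantizes $D/L$, and $U$ acts on it on the right.
Cocommutativity of $M_\lf$ says that
\begin{equation}\label{comm}
bf=\textstyle\sum(f\cdot R')(b\cdot R''),\qquad b,f\in\A.
\end{equation}

\begin{prop}\label{dict}
{\rm(i)} Flat $\dd$-stable subbimodules $I\subset P$ correspond bijectively to flat
$U_+$-stable two-sided ideals $K\subset\A$, by
$$K=T^\perp,\qquad T=\{t\in M_\lf: J(1_\g\ot t)\in I^\perp\}.$$
The same holds modulo $\hbar^n$. Modulo $\hbar^2$, $I_0$ corresponds to the undeformed
ideal of $G/H\subset D/L$.

{\rm(ii)} There is an algebra isomorphism $\A\cong(P\ot A_\x)^\dd$ which takes $K$ to
$(I\ot A_\x)^\dd$.

{\rm(iii)} The substitution $\hbar\mapsto-\hbar$ is an antiautomorphism of
$(P\ot A_\x)^\dd$.
\end{prop}
\begin{proof}
(i) The map $a\mapsto a1_\g$ identifies $U_-$ with $F(M_\g)$ as a module coalgebra. So
$F(M_\g)\ot F(M_\lf)$ is a Hopf module over $U_-$, with coinvariants $1_\g\ot F(M_\lf)$. By
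the fundamental theorem on Hopf modules, its Hopf submodules are the spaces
$U_-(1_\g\ot T)\cong U_-\ot T$. Such a space is $U$-stable exactly when $T$ is
$U_+$-stable. It is a right $F(M_\lf)$-subcomodule exactly when $T$ is a right coideal. By
\eqref{comm}, a $U_+$-stable right ideal is two-sided. The last assertion holds because
$r(1_\g\ot t)=0$.

(ii) Since $R\in U_+\ot U_-$, the map $t\mapsto1_\g\ot t\ot1_\x$ is a coalgebra map from
$F(M_\lf)$ to the braided product $F(M_\g)\ot F(M_\lf)\ot F(M_\x)$. Restricting invariant
functionals along it gives a homomorphism $(P\ot A_\x)^\dd\to\A$, which is bijective modulo
$\hbar$. An invariant functional kills $U_-(1_\g\ot T)\ot F(M_\x)$ if and only if it kills
$1_\g\ot T\ot1_\x$.

(iii) Let $m_\beta$ be the product in a braided tensor product of commutative algebras.
Then $m_\beta\circ\beta^{-1}=m_{\beta^{-1}}$. Indeed, the crossings of $m_\beta$ cancel
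against crossings of $\beta^{-1}$, the crossings between two copies of one algebra are
absorbed by its product, and the remaining crossings are those of $m_{\beta^{-1}}$. On
invariants $\beta^{-1}$ is the flip. As $\Phi$ is even, $m_{\beta^{-1}}$ is obtained from
$m_\beta$ by $\hbar\mapsto-\hbar$.
\end{proof}

\subsection{From junctions to homogeneous spaces}
In this section we assume Theorem \ref{junction} and return to the notation of Chapter 1.

\begin{proof}[Proof of Theorem \ref{main}]
We first quantize $Y$. The stabilizer in $\dd$ of each point of $X$ is Lagrangian. So the
transpose of $J^{-1}$ defines an associative bidifferential product on $\OO_Y[[\hbar]]$,
whose completion at each point is an algebra of the form $\A$.

The computation of the product of $U_+$ in the proof of \cite[Proposition 1.4]{EK2} applies
to its action on any module. It shows that the element of $U_+$ labelled by
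$y\in U(\g)\subset M_\x$ acts as $\sum_jc_j\,d_j(y)$. Here
$\sum c_j\ot d_j=1+O(\hbar^2)$ is a fixed element of $U(\dd)^{\ot2}[[\hbar]]$, and $d_j(y)$
refers to the action on $M_\x=U(\g)[[\hbar]]$. By \cite[Lemma 1.5]{EK2}, the transposes
$d_j^t$ are globally defined differential operators on $G$. Put
$$\Delta f=\textstyle\sum_j(d_j^t\ot1)\Delta_0(c_j^tf).$$
The axioms of a multiplicative coaction are identities between algebraic or analytic
differential operators. They hold in the formal neighborhood of the unit of $G$, hence
everywhere. (On a real manifold all the coefficients are analytic.)

Let $\mathcal M$ be the sheaf of $\hbar$-series of differential operators
$\OO_Y\to\OO_X$. It is a left $D_X$-module with a commuting action of $\dd$. As a bundle it
is $G\times_HM_\lf$. A characteristic junction $I$ is $H$-stable, so it defines a subbundle
$$\mathcal N=G\times_HI^\perp\subset M_\g\ot\mathcal M,$$
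stable under $G$ and $\dd$. The derivative of the $G$-action differs from the action of
$\g\subset\dd$ by the action of the corresponding vector fields on $X$. These generate $D_X$
over $\OO_X$, so $\mathcal N$ is a $D_X$-submodule.

The Hopf module decomposition in Proposition \ref{dict}(i) commutes with $D_X$. It yields a
flat $D_X[[\hbar]]$-submodule $\mathcal T\subset\mathcal M$ whose fibers are $U_+$-stable
subcoalgebras. Modulo $\hbar^2$ it is freely generated by the restriction map
$\OO_Y\to\OO_X$. Thus locally $\mathcal T=D_X[[\hbar]]\rho$, where $\rho$ is the restriction
modulo $\hbar^2$ and $\rho(1)=1$. Two such generators differ by an element of
$1+\hbar^2D_X[[\hbar]]$. If $H^1(X,D_X)=0$, a global generator is found order by order.

The kernel of $\rho$ is the annihilator of the fibers of $\mathcal T$, so it is a sheaf of
ideals. It is preserved by the coaction near the unit of $G$, and therefore everywhere. The
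quotient $\OO_Y[[\hbar]]/\ker\rho$ is the required sheaf, and $\rho$ trivializes it.

To see locality, let $E_0$ be the pullback under a local retraction $Y\to X$, and put
$E=E_0(\rho E_0)^{-1}$. The operations on $X$ are $\rho(Ef*Ef')$ and
$(1\ot\rho)\Delta(Ef)$. They are differential, and they have the prescribed form modulo
$\hbar^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coideal}]
Here $\lf=\h\oplus(\h^\perp\cap\x)$. A junction for $(\dd,\g,\lf)$ gives an ideal
$T^\perp\subset\A$ quantizing the $\g$-orbit of the base point. By the mirror image of
Proposition \ref{dict}(i), a junction for $(\dd,\lf,\x)$ gives an ideal of the same algebra
quantizing the $\x$-orbit. The two orbits are transversal and of complementary dimension.
By Lemma \ref{sum}, the quotient by the sum of the ideals is $k[[\hbar]]$. So $T$ contains
a group-like element $v\equiv1_\lf\bmod\hbar$. The map $U_+\to T$, $a\mapsto av$, is a
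surjection of module coalgebras, and its kernel is the required ideal.
\end{proof}

\subsection{Two lemmas on stable ideals}
Let $k=\bar k$, and fix lifts $\tilde y\in U_+$ of the elements $y\in\g$. These lifts
generate $U_+$ topologically.

\begin{lem}\label{auto}
If $\x\cap\lf=0$, every flat two-sided ideal $K\subset\A$ is $U_+$-stable.
\end{lem}
\begin{proof}
Suppose $K\cdot U_+\subset K+\hbar^n\A$, as is true for $n=0$. For $f\in K$ write
$f\cdot\tilde y_\alpha\equiv\hbar^n\nu_\alpha\bmod K$. By flatness,
$(bf-fb)/\hbar\in K$ for all $b$. Then \eqref{comm} gives
$\sum\nu_\alpha\,(b\cdot x^\alpha)\in K+\hbar\A$. The $x^\alpha$ form a frame on $D/L$, so
$\nu_\alpha\in K+\hbar\A$. This proves the inclusion for $n+1$.
\end{proof}

\begin{lem}\label{extend}
Let $\tf$ be a commutative Lie algebra of semisimple skew derivations of $\dd$ preserving
$\g$, $\x$ and $\lf$. Suppose $\h=\rr\oplus\h_+$, where $\rr$ is reductive and its center
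acts on $\dd$ by elements of $\tf$. Suppose some element of $\tf$ vanishes on $\rr$ and has
positive integer eigenvalues on $\h_+$. Then every $\tf$-stable junction modulo $\hbar^n$,
$n\ge2$, extends to a $\tf$-stable junction modulo $\hbar^{n+1}$.
\end{lem}
\begin{proof}
The corresponding ideal of $\A/\hbar^n$ is generated by weight vectors $f_i\in\A$ which
reduce to coordinates normal to $G/H$. Put $K=\sum f_i\A+\hbar^{n+1}\A$. Then
$K\cdot U_+\subset K+\hbar^n\A$, and \eqref{comm} gives
$$[f_i,\A]\subset\hbar K+\hbar^{n+1}\A.$$
So $K$ is two-sided, and the Koszul relations among the $f_i$ lift. Hence $\A/K$ is flat
over $k[\hbar]/\hbar^{n+1}$.

For $y\in\g$ and $f\in K$ write $f\cdot\tilde y\equiv\hbar^n\nu(y)(f)\bmod K$. The function
$\nu(y)(f)\in\OO(G/H)$ depends only on $y$ and on $f$ modulo $\hbar$. By the Leibniz rule,
$\nu(y)$ is a normal vector field along $G/H$. Applying two lifts in succession shows that
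$\nu$ is a 1-cocycle of $\g$. If $\nu$ is the coboundary of $\chi$, replacing $f_i$ by
$f_i-\hbar^n\chi(f_i)$ makes $K$ stable under $U_+$.

The normal space at the base point is $\dd/(\g+\lf)=\h^*$. By Shapiro's lemma it suffices to
show that the induced cocycle $\nu_0:\h\to\h^*$ is a coboundary. It is $\tf$-invariant, so
by positivity it lies in $\rr^*\ot\rr^*$. The center of $\rr$ lies in $U_+$ and preserves
$K$, so $\nu_0$ vanishes on it. Thus $\nu_0$ comes from a cocycle of the semisimple algebra
$[\rr,\rr]$ with values in $\rr^*$. It is a coboundary by Whitehead's lemma. Finally we
replace $\chi$ by its $\tf$-invariant component.
\end{proof}

\section{Parabolic subalgebras and nilpotent orbits}

In Chapters 4 and 5 scalars are extended to $\bar k$.

\subsection{Coisotropic subalgebras of semisimple Lie algebras}
Call an involutive automorphism of a semisimple quadratic Lie algebra a \emph{swap} if it
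changes the sign of the form and preserves no simple factor. The next lemma is a variant of
the known classification of Lagrangian subalgebras \cite{De}.

\begin{lem}\label{cois}
Let $\q$ be a coisotropic subalgebra of a semisimple quadratic Lie algebra $\s$. Let
$\m\oplus\uu$ be a Levi decomposition of a minimal parabolic subalgebra containing $\q$.
Then
$$\q=\uu\oplus\m_1^\sigma\oplus\m_2\oplus\q_0,$$
where $[\m,\m]=\m_1\oplus\m_2$ is a sum of ideals, $\sigma$ is a swap of $\m_1$, and $\q_0$
is central in $\m$. In particular $\uu$ is the largest ideal of $\q$ consisting of nilpotent
elements, so the parabolic subalgebra is determined by $\q$.
\end{lem}
\begin{proof}
We have $\uu=(\m\oplus\uu)^\perp\subset\q$. The image of $\q$ in $[\m,\m]$ lies in no proper
parabolic subalgebra, so it is semisimple by the Borel--Tits theorem. It is therefore a
direct summand of $\q\cap\m$. It is coisotropic in $[\m,\m]$, so it is a sum of ideals
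$\kk\oplus\m_2$, where $\kk$ is its orthogonal complement. The algebra $\m_2$ acts trivially
on $\kk$ and on $[\m,\m]/(\kk\oplus\m_2)=\kk^*$. So $\m_2$ is an ideal of $[\m,\m]$, and
$\kk$ is Lagrangian in the complementary ideal $\m_1$.

As a $\kk$-module, $\m_1\cong\kk\oplus\kk$. It follows that the isotypic component of each
simple factor $\kk_j$ is an ideal of $\m_1$. This ideal is not simple, because its Killing
form does not vanish on $\kk_j$. So it has two simple factors, and $\kk_j$ is the graph of
an isomorphism between them which changes the sign of the form.
\end{proof}

\subsection{Parabolic reduction}

\begin{prop}\label{parab}
Let $\dd=\s\oplus\dd_1$ be an orthogonal sum of ideals with $\s$ semisimple. Let
$\p\subset\s$ be parabolic, and put $\cc=\p\oplus\dd_1$. Let $\lf$ be Lagrangian, let $\q$
be its projection to $\s$, and assume that $\z=\q/\q^\perp$ is abelian. If these data are
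defined over $k$, then $(\dd,\lf,\lf_\cc)$ has a junction defined over $k$ and stable under
all automorphisms of the data.
\end{prop}
\begin{proof}
Let $\z^-$ be $\z$ with the opposite form, and write $[y]\in\z$ for the class of $y\in\q$.
Consider the Lagrangian subalgebras
$$\lambda=\{(y,[y]):y\in\q\}\subset\s\oplus\z^-,\qquad
\lambda_1=\{([y],y_1):(y,y_1)\in\lf\}\subset\z\oplus\dd_1,$$
and put $\lambda_\p=\lambda\cap(\p\oplus\z^-)+\p^\perp$. Reduction by the coisotropic
subalgebra $\s\oplus\operatorname{diag}\z\oplus\dd_1$ takes $\lambda\oplus\lambda_1$ to
$\lf$, and $\lambda_\p\oplus\lambda_1$ to $\lf_\cc$. Since $\lambda_1$ projects onto $\z$,
Lemma \ref{ops}(ii) applies. So it suffices to find a junction for
$(\s\oplus\z^-,\lambda,\lambda_\p)$ which is defined over $k$ and stable under the
stabilizer $Q$ of $(\q,\p)$ in $\operatorname{Aut}\s$.

Apply Lemma \ref{cois}, choosing $\m$ to contain a Cartan subalgebra lying in $\p$. We have
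$\m_2=0$. Write $\m=\m_+\oplus\sigma\m_+\oplus\m_0$, with $\m_0$ the center. Then
$\p\cap\m=\p_1\oplus\sigma\p_2\oplus\m_0$, where $\p_1,\p_2$ are parabolic in $\m_+$. Choose
a Cartan subalgebra $\tf_+\subset\p_1\cap\p_2$ and a triangular decomposition
$\m_+=\n_-\oplus\tf_+\oplus\n_+$. Put $\tf=\ad(\m_0\oplus(1+\sigma)\tf_+)$.

Let $\uu^-$ be the nilradical opposite to $\uu$. Let $\x_0$ be a Lagrangian complement to
the part of $\lambda$ lying in $\tf_+\oplus\sigma\tf_+\oplus\m_0\oplus\z^-$. Then
$$\x=\uu^-\oplus\n_+\oplus\sigma\n_-\oplus\x_0$$
is a $\tf$-stable Lagrangian subalgebra complementary to $\lambda$. We also have
$$\h=\lambda\cap\lambda_\p=(\uu\cap\p)\oplus(1+\sigma)(\p_1\cap\p_2)
\oplus\bigl(\lambda\cap(\m_0\oplus\z^-)\bigr).$$
Let $\eta_1,\eta_2\in\tf_+$ be integral grading elements defining $\p_1,\p_2$. Let
$\eta_0\in\m_0$ have large positive integer eigenvalues on $\uu$. Then
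$\eta_0+(1+\sigma)(\eta_1+\eta_2)$ has nonnegative eigenvalues on $\h$. Its centralizer in
$\h$ is reductive, with center acting through $\tf$. So Lemma \ref{extend} applies.

The Lie algebra of $Q$ is the intersection of $\p$ with the normalizer
$\uu\oplus(1+\sigma)\m_+\oplus\m_0$ of $\q$. It acts on $\s\oplus\z^-$ as $\ad\h+\tf$. A
junction is $\dd$-stable, hence stable under $\ad\h$. So a $\tf$-stable junction is stable
under the identity component $Q^\circ$.

Start with $I_0$ modulo $\hbar^2$, and suppose that a $Q$-stable junction modulo $\hbar^n$
has been found over $k$. Its $Q^\circ$-stable extensions modulo $\hbar^{n+1}$ form an affine
space, which is nonempty by Lemma \ref{extend}. The finite group $Q/Q^\circ$ has a fixed
point in it. The $Q$-stable extensions are the solutions of a system of linear equations
over $k$, so one of them is defined over $k$. We pass to the limit in $n$.
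\end{proof}

\subsection{Nilpotent orbits}
We use the following known result.

\begin{thm}[\cite{L1,L2,LMM}]\label{unip}
To every nilpotent coadjoint orbit $\mathbb O$ of a semisimple Lie algebra $\rr'$ one can
attach a two-sided ideal $I_{\mathbb O}\subset U(\rr')$ with these properties.

{\rm(i)} Near $\mathbb O$, the ideal $\operatorname{gr}I_{\mathbb O}$ defines the reduced
subscheme $\mathbb O$.

{\rm(ii)} $I_{\mathbb O}$ is stable under the antiautomorphism equal to $-1$ on $\rr'$.

{\rm(iii)} The assignment commutes with isomorphisms, including semilinear ones.
\end{thm}

Here $I_{\mathbb O}$ is the unipotent ideal of \cite{LMM}. It is the kernel of the map from
$U(\rr')$ to the canonical quantization of $\mathbb C[\mathbb O]$, that is, the quantization
with parameter zero in the classification of \cite{L2}. Property (i) says that it has
multiplicity one on $\mathbb O$ (see \cite[Lemma 3.7]{L1} and \cite{LMM}). Properties (ii)
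and (iii) hold because the parameter changes sign on passing to the opposite algebra and is
defined algebraically. In particular, for split $\rr'$ the ideal is defined over $\mathbb Q$,
and hence over any $\bar k$.

We write $U^\hbar(\rr')$ for the Rees algebra, with relations $ab-ba=\hbar[a,b]$, and
$I_{\mathbb O}^\hbar$ for the Rees ideal.

\begin{prop}\label{nilp}
Let $(\dd,\g,\lf_0)$ be a triple. Put $\rr=\g\cap\lf_0$ and $\rr'=[\rr,\rr]$. Assume:

{\rm(a)} $\rr$ acts semisimply on $\dd$, and $\vv\cong\rr^*$ is an $\rr$-stable complement
to $\g+\lf_0$;

{\rm(b)} $\xi\in\vv$ is a nilpotent element of $\rr'^*\subset\rr^*$;

{\rm(c)} some Lagrangian subalgebra $\x$, normalized by a Cartan subalgebra of $\rr$, is
complementary to both $\g$ and $\lf_0$.

\noindent Put $\lf=e^{\ad\xi}\lf_0$. Then $(\dd,\g,\lf)$ has a junction stable under every
semilinear automorphism of the data $(\dd,\g,\lf_0,\vv,\xi)$.
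\end{prop}
\begin{proof}
Let $\mathbb O$ be the orbit of $\xi$. Choose $\eta\in\rr'$ from an
$\mathfrak{sl}_2$-triple for $\xi$, so that $[\eta,\xi]=2\xi$ (take $\eta=0$ if $\xi=0$).
After conjugating $\x$ we may assume that $\eta$ normalizes it. Then $\ad\eta$ grades
$P_0=A_\g\ot A_{\lf_0}$ and $\A_0=(P_0\ot A_\x)^\dd$. Call an element \emph{even} if it is
fixed by $\hbar\mapsto-\hbar$. By Proposition \ref{dict}(iii), the even elements form a Lie
algebra under $[\,,]/\hbar$.

\emph{Step 1. Coordinates on $\A_0$.} Since $\x$ gives a frame on $D/L_0$, the symplectic
leaf through the base point is the $G$-orbit. Its conormal space is
$(\g+\lf_0)^\perp=\rr$. Let $f,f'$ vanish on the orbit, with differentials $a,a'\in\rr$. The
formula of Section 1.1 shows that $\{f,f'\}$ has differential $\pm[a,a']$. We absorb this
universal sign into the identification of the conormal space with $\rr$.

Take homogeneous Darboux--Weinstein coordinates along the leaf. By the Poincar\'e lemma they
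lift, order by order in $\hbar^2$, to even homogeneous elements $p_i,q_i\in\A_0$ satisfying
the Weyl relations. Their centralizer $W$ is a flat quantization of the transversal slice.
This is the usual quantum splitting, as in \cite{L3}. By Whitehead's lemma, the inclusion of
$\rr'$ in the conormal space lifts to a graded Lie homomorphism
$\mu:\rr'\to(W,[\,,]/\hbar)$ with even values.

The map $(g,v)\mapsto g\exp v$ identifies $D/L_0$ with the bundle over the $G$-orbit with
fiber $\vv$. Hence $P_0^\dd=A_{\lf_0}^\g$ is the algebra of $\rr$-invariant formal functions
on $\vv$. Let $\zeta\subset P_0^\dd$ be the space of linear functions on $\vv$ given by the
center of $\rr$. Its elements are even, central in $\A_0$, and of weight zero. Together,
$p_i$, $q_i$, $\mu(\rr')$ and $\zeta$ give a coordinate system.

\emph{Step 2. Translation by $\xi$.} For homogeneous $f\in A_{\lf_0}$ define
$\tau f\in A_\lf$ by
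$$(\tau f)(u1_\lf)=\textstyle\sum_n f(u\xi^n1_{\lf_0})/n!,\qquad u\in U(\dd).$$
The sum is finite for weight reasons. The same formula applies to homogeneous elements of
tensor products having $A_{\lf_0}$ as a factor. It commutes with $\dd$ and with the
undeformed products. So $\tau$ maps the homogeneous elements of $\A_0$ multiplicatively to
$\A=(P\ot A_\x)^\dd$, and it is continuous in each weight.

Consider, modulo $\hbar$, the Jacobian of our coordinates with respect to a homogeneous basis
of $\x$. It is homogeneous with nonzero constant term. So it has weight zero, and $\tau$
preserves its value at the base point. Hence $\x\cap\lf=0$, and the translated functions,
minus their values, are coordinates on $D/L$. Thus $\A$ is the completion at a point of the
tensor product of a Weyl algebra, $\bar k[\zeta]$ and $U^\hbar(\rr')$.

At this point $\tau\zeta$ vanishes. The value of $\tau\mu$ is $\pm\xi$ plus terms of weight
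greater than $2$, so it lies in $\mathbb O$ by Kostant's lemma. Let $K\subset\A$ be generated
by $\tau\zeta$ and $\tau\mu(I^\hbar_{\mathbb O})$. By Theorem \ref{unip}(i), $K$ is a flat
two-sided ideal deforming the symplectic leaf, which is $G/H$. By Lemma \ref{auto} it is
$U_+$-stable, so $K=(I\ot A_\x)^\dd$ for a flat subbimodule $I$. By Theorem \ref{unip}(ii),
$K$ is stable under $\hbar\mapsto-\hbar$, so it is undeformed modulo $\hbar^2$. Therefore $I$
is a junction.

\emph{Step 3. Independence of the choices.} Keep $\eta$, and let $(\x',\mu')$ be another
choice, leading to a junction $I'$. Both $\mu$ and $\mu'$ take values in the associative
local algebra
$$\B=(P_0\ot A_\x\ot A_{\x'})^\dd.$$
Let $\mathcal I_1$ be its maximal ideal. Let $\mathcal I_2$ consist of the elements which
vanish, modulo $\hbar$, over the diagonal orbit in $D/G\times D/L_0$. The undeformed ideal of
this orbit is an ideal of $P_0/\hbar^2$, so $[\mathcal I_2,\B]\subset\hbar\mathcal I_2$.

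Give $\mathcal I_j$ degree $j$, and let $\B^n$ be the sum of the products of these ideals of
total degree at least $n$. This filtration is complete, has finite-dimensional quotients, and
satisfies $[\B^a,\B^b]\subset\hbar\B^{a+b-2}$. The maps $\mu,\mu'$ take values in
$\mathcal I_2$ and have the same differential. So they agree modulo $\B^3+\bar k\hbar$. Since
$\rr'$ is perfect, they agree modulo $\B^3$.

If they agree modulo $\B^n$ with $n\ge3$, their difference is a 1-cocycle of $\rr'$ in
$\B^n/\B^{n+1}$. It is the coboundary of some $w\in\B^n$, and $\exp(\pm\hbar^{-1}\ad w)$
removes it. So $\mu$ and $\mu'$ are conjugate by a convergent product of such automorphisms.
These automorphisms preserve every flat two-sided ideal.

The homogeneous $f\in\B$ with $\tau f\in I\ot A_\x\ot A_{\x'}$ span, topologically, a flat
two-sided ideal. It contains $\zeta$ and $\mu(I^\hbar_{\mathbb O})$, hence also
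$\mu'(I^\hbar_{\mathbb O})$. By Proposition \ref{dict}, $I'\subset I$. By symmetry $I'=I$.

By Kostant's theorem, two choices of $\eta$ are conjugate under the unipotent radical of the
centralizer of $\xi$. Its Lie algebra lies in $\g\cap\lf$, so this group preserves every
junction. Thus $I$ depends only on $(\dd,\g,\lf_0,\vv,\xi)$, and the invariance follows from
Theorem \ref{unip}(iii).
\end{proof}

\section{Existence of junctions}

We prove Theorem \ref{junction} by induction on $\dim\dd$, the case $\dd=0$ being trivial.

\subsection{Reduction to two cases}
We begin with a standard decomposition of quadratic Lie algebras (compare \cite{KO}). Let
$\ii$ be maximal among the characteristic isotropic ideals. By Corollary \ref{ideal} we may
assume
\begin{equation}\label{zero}
\g\cap\ii=\lf\cap\ii=0.
\end{equation}
The socle of the $\dd$-module $\ii^\perp/\ii$ meets its orthogonal complement trivially, by
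maximality of $\ii$. So this module is semisimple, and $\ii^\perp/\ii$ is a reductive Lie
algebra. Since $[\ii,\ii^\perp]=0$, its semisimple part lifts to a characteristic ideal $\s$
of $\dd$. We obtain an orthogonal decomposition $\dd=\s\oplus\dd_1$, in which
$\ii\subset\dd_1$ and $\ii^\perp\cap\dd_1$ is nilpotent.

Let $\q$ and $\q_1$ be the projections of $\g$ to $\s$ and $\dd_1$. They are coisotropic, and
$\g$ induces an isomorphism $\q/\q^\perp\cong\q_1/\q_1^\perp$ changing the sign of the form.
By Lemma \ref{cois} this algebra is reductive, with semisimple part $\m_2$. The images in it
of $\q_1\cap\ii$ and $\q_1\cap\ii^\perp$ are nilpotent ideals, so they are central. They are
also orthogonal complements of each other. Hence $\m_2=0$, and $\q/\q^\perp$ is abelian. The
same holds with $\lf$ in place of $\g$.

Suppose the parabolic subalgebra $\p$ determined by $\q$ is proper. Put $\cc=\p\oplus\dd_1$.
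It is characteristic, $\g_\cc=\g$, and $0\ne\cc^\perp\subset\g\cap\cc$. Proposition
\ref{parab} gives a characteristic junction for $(\dd,\lf_\cc,\lf)$. The induction hypothesis
and Lemma \ref{ops}(iii) then finish the proof.

So we may assume $\p=\s$, both for $\g$ and for $\lf$. Then their projections to $\s$ are the
fixed subalgebras of two swaps. These are Lagrangian, so the triple is a direct sum of triples
in $\s$ and in $\dd_1$. By induction we are left with the cases $\dd=\s$ and $\s=0$.

\subsection{The semisimple case}
Let $\dd=\s$, $\g=\s^\sigma$ and $\lf=\s^{\sigma'}$, where $\sigma,\sigma'$ are swaps. Write
the Jordan decomposition of $\sigma'\sigma$ as $\theta e^{2\ad\xi}$. Conjugation by $\sigma$
inverts $\sigma'\sigma$, so
$$\sigma\theta\sigma=\theta^{-1},\qquad\sigma\xi=-\xi,\qquad\theta\xi=\xi,\qquad
\sigma'=e^{\ad\xi}(\theta\sigma)e^{-\ad\xi}.$$
Put $\lf_0=\s^{\theta\sigma}$, so that $\lf=e^{\ad\xi}\lf_0$. The $(+1)$-eigenspace of
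$\sigma$ in $\s^\theta$ is $\rr=\g\cap\lf_0$. Let $\vv$ be the $(-1)$-eigenspace. All these
data are characteristic.

Two involutions without fixed points divide the set of simple factors into cycles of even
length. So $\s=\s_+\oplus\sigma\s_+$ for an ideal $\s_+$ with $\sigma'\s_+=\sigma\s_+$, and
$\theta$ preserves $\s_+$. Then $\rr=(1+\sigma)\s_+^\theta$ and
$\vv=(1-\sigma)\s_+^\theta$. This gives conditions (a) and (b) of Proposition \ref{nilp}.

By \cite[\S\S7--8]{St}, there is a $\theta$-stable triangular decomposition
$\s_+=\n_-\oplus\tf_+\oplus\n_+$, and $\tf_+^\theta$ is a Cartan subalgebra of
$\s_+^\theta$. Put $\tf=\tf_+\oplus\sigma\tf_+$. Suppose the Lagrangian subspaces
$\g\cap\tf$ and $\lf_0\cap\tf$ of $\tf$ meet in even codimension. Then they have a common
Lagrangian complement $\x_0$, and $\x=\n_+\oplus\sigma\n_-\oplus\x_0$ satisfies (c).
Proposition \ref{nilp} gives a characteristic junction.

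If the codimension is odd, add to $\dd$ an abelian hyperbolic plane on which linear
automorphisms act trivially. Add one of its isotropic lines to $\g$, and the other to $\lf$
and $\lf_0$. This changes the parity, so the enlarged triple has a $\Gamma$-stable junction.
It is a submodule of $P[[u,v]]$ stable under $u,v,\partial_u,\partial_v$. So it has the form
$I[[u,v]]$, and $I$ is the required junction.

\subsection{The cotangent case}
Let $\s=0$. By \eqref{zero}, $\dd=\g+\ii^\perp$. The image of $\g\cap\ii^\perp$ in the
abelian algebra $\ii^\perp/\ii$ is then a characteristic Lagrangian $\dd$-submodule. By
maximality, $\ii=\ii^\perp$. Thus $\dd=\g\ltimes\g^*$ with $\g^*=\ii$, and
$$\lf=\{y+\omega(y,\cdot):y\in\g\}$$
for a 2-cocycle $\omega$ on $\g$.

If $\bb\ne0$ is a characteristic ideal of $\g$ with $\omega(\bb,\bb)=0$, then Corollary
\ref{ideal} applies to the ideal $\bb\oplus\g^*$. So assume that there is no such ideal.

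Now let $\bb$ be the largest nilpotent ideal of $\g$. The cocycle identity shows that the
center of $\bb$ is $\omega$-orthogonal to $[\bb,\bb]$. Their intersection is therefore zero,
and $\bb$ is abelian. The same identity shows that $\omega|_\bb$ is $\g$-invariant. Its
kernel is a characteristic isotropic ideal, so it is nondegenerate. The socle argument of
Section 5.1 shows that $\bb$ is a semisimple $\g$-module.

The $\omega$-orthogonal complement $\af$ of $\bb$ is a subalgebra, and $\g=\af\ltimes\bb$.
Since $[\g,\operatorname{rad}\g]\subset\bb$, the algebra $\af$ is reductive. Write
$\af=\af'\oplus\z$, with $\z$ the center. The action of $\z$ on $\bb$ is diagonalizable. It
is faithful by maximality of $\bb$. Automorphisms permute its weights, so they act on $\z$
through a finite group. Hence the kernel $\z_0$ of $\omega|_\z$ has a characteristic
complement $\z_1$.

The subspaces $\af',\z,\bb$ are mutually $\omega$-orthogonal. On $\af'$ we have
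$\omega(y,y')=\phi([y,y'])$ for a unique $\phi\in\af'^*$. Identify $\af'^*$ with $\af'$ by
the Killing form, and let $\phi=\phi_s+\xi$ be the Jordan decomposition. Extend $\xi$ by zero
on $\z\oplus\bb$, and put $\lf_0=e^{-\ad\xi}\lf$. Then $\rr=\g\cap\lf_0$ is the sum of $\z_0$
and the centralizer of $\phi_s$ in $\af'$. It acts semisimply on $\dd$.

Let $\vv\subset\g^*$ be the annihilator of $[\af',\phi_s]\oplus\z_1\oplus\bb$, and let
$\x=\g^*$. These data are characteristic and satisfy (a), (b) and (c). Proposition \ref{nilp}
gives a characteristic junction. This completes the proof of Theorem \ref{junction}, and with
it the proofs of Theorems \ref{main} and \ref{coideal}. \qed

\medskip
\noindent{\bf Remarks.} 1. Finite dimensionality cannot be dropped. As observed at the end of
\cite{EK2}, the plane has no quantization equivariant under all symplectic diffeomorphisms.

2. For an algebraic or complex space with $H^1(X,D_X)\ne0$, we do not claim that the quantized
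sheaf has a global trivialization. We also make no claim for associators that are not even.

\end{document}
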